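\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Int}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Small loose charts and the h-principle for Engel structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Engel structures on any $4$-manifold satisfy the h-principle in its parametric and relative form, without any looseness or overtwistedness assumption. In particular, two Engel structures are homotopic whenever they are formally homotopic, so that up to homotopy there are no tight Engel structures. This answers the question left open by Casals, P\'erez, del Pino, and Presas \cite{cppp17}.
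\end{abstract}

\maketitle

\section{Introduction}

Two contact structures on a $3$-manifold can be homotopic as plane fields without being homotopic as contact structures \cite{ben83}, and the h-principle holds only for the overtwisted ones \cite{eli89}. For even-contact structures it holds without restriction \cite{mcd87}. Engel structures are closely related to both classes, and it has been unclear which of the two they resemble. We show in this paper that they are completely flexible.

An \emph{Engel structure} on a $4$-manifold $M$ is a plane field $\D$ such that $\E=[\D,\D]$ has rank $3$ and $[\E,\E]=TM$. There is then a unique line field $\W\subseteq\E$ with $[\W,\E]\subseteq\E$, and it lies in $\D$. The Lie bracket induces isomorphisms
\begin{equation}\label{eq:isos}
\det\D\cong\E/\D,\qquad \det(\E/\W)\cong TM/\E .
\end{equation}
A \emph{formal Engel structure} is a complete flag $\W\subseteq\D\subseteq\E\subseteq TM$ together with isomorphisms as in \eqref{eq:isos}. We call it \emph{genuine} on an open set if it is induced there by an Engel structure. By Engel's normal form, each point of an Engel manifold has a \emph{Darboux chart} $(x,y,v,w)$ in which $\D$ is the standard structure of the jet space $J^2(\R,\R)$,
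\begin{equation}\label{eq:darboux}
\D=\langle \partial_w,\ \partial_x+v\partial_y+w\partial_v\rangle,\qquad \W=\langle\partial_w\rangle .
\end{equation}
Such charts also exist for smooth families of Engel structures: one straightens $\W$, applies Darboux's theorem with parameters to the contact structure $\E/\W$, and lets $w$ be the slope of $\D/\W$.

On open manifolds the absolute h-principle follows from Gromov's work \cite{gro86}. Vogel \cite{vog09} constructed Engel structures on all parallelizable $4$-manifolds. The following theorem collects the strongest results on closed manifolds that are known to us.

\begin{thm}\label{thm:known}
Let $M$ be a closed $4$-manifold.

(i) \textnormal{\cite{cppp17}} The inclusion of the space of Engel structures into the space of formal Engel structures is surjective on all homotopy groups.

(ii) \textnormal{\cite{cpp20}} Two loose families of Engel structures are homotopic if and only if they are formally homotopic.

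(iii) \textnormal{\cite{pv20}} The h-principle holds for Engel structures that contain a fixed overtwisted disc.
\end{thm}

These results leave open whether the map in (i) is injective, even on $\pi_0$. In other words, it was not known whether there are \emph{tight} Engel structures, which cannot be deformed into loose or overtwisted ones. It was also not known whether a formal extension of an Engel germ can always be replaced by a genuine one. Our main result settles both questions.

\begin{thm}\label{thm:main}
Let $M$ be a $4$-manifold without boundary, $A\subseteq M$ a closed subset, and $P$ a closed disc of dimension $k\geq0$. Consider a smooth family of formal Engel structures on $M$, parametrized by $p\in P$, which is genuine near $A\times P$ and for all $p$ near $\partial P$. Then this family is homotopic to a family of Engel structures, through a homotopy of formal Engel structures that is constant near $A\times P$ and near $M\times\partial P$.
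\end{thm}

\begin{rmk}
Gray stability fails for Engel structures, so the theorem says nothing about their classification up to diffeomorphism. We also do not claim that the resulting plane fields are $C^0$-close to the given ones.
\end{rmk}

One step of the proof uses a rescaling, as in Nakamura's work \cite{nak21} on the energy of isotopies of loose Legendrians in the sense of \cite{mur12}, which builds on \cite{drs20}. There, a construction that takes place in a fixed chart is made arbitrarily cheap by conjugating it with a dilation of a jet space, and a small loose chart is carried along the whole isotopy. We use the dilations
\begin{equation}\label{eq:dilation}
(x,y,v,w)\mapsto(\lambda x,\lambda^2y,\lambda v,w)
\end{equation}
of $J^2(\R,\R)$. The quantity to be made small is now the holonomy of a vector field tangent to $\D$. In contrast to the Legendrian case, the model that we shrink is already present in the standard structure \eqref{eq:darboux}, so no assumption on $\D$ is needed.

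The proof has four ingredients. As in \cite{cppp17}, we choose a vector field $Y$ tangent to $\D$ and regard $\D$ as a family of curves in the $2$-sphere, one for each orbit of $Y$. The Engel condition holds wherever these curves have non-zero curvature. (1) A short immersed arc can be given positive curvature once a loop has been inserted into it (Lemma \ref{lem:convexify}). (2) Inserted loops can be moved along the orbits without destroying the Engel condition, even through the points where $Y$ is tangent to $\W$ (Lemma \ref{lem:insert}). (3) By a theorem of Little \cite{lit70}, loops can be created on a curved arc that already makes several turns. We call a family of such arcs a loose chart (Lemma \ref{lem:deliver}). (4) In every Engel structure, $Y$ can be modified with arbitrarily small holonomy so that all orbits through a given compact set pass through loose charts (Propositions \ref{prop:shrink} and \ref{prop:cover}). The structure $\D$ is not changed in this step.

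The use of loops in (1) and (3) goes back to \cite{lit70,sal15}, and in Engel topology to \cite{pin18,cpp20}. The new ingredients are (2) and (4). The model in (4) cancels its own holonomy by running backwards along itself, an idea familiar from Wilson's plug \cite{wil66}.

Theorem \ref{thm:main} has the following consequences.

\begin{cor}\label{cor:equivalence}
For every $4$-manifold without boundary, the inclusion of the space of Engel structures into the space of formal Engel structures is a weak homotopy equivalence. In particular, homotopy classes of Engel structures with oriented $\W$ and $\D$ correspond bijectively to homotopy classes of trivializations of the tangent bundle.
\end{cor}

\begin{cor}\label{cor:extension}
An Engel structure defined near the boundary of a compact $4$-manifold extends over the manifold if and only if it extends as a formal Engel structure. Two formally homotopic extensions are homotopic, both homotopies being relative to the boundary.
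\end{cor}

\begin{cor}\label{cor:cartan}
Let $\xi_0$ and $\xi_1$ be positive contact structures on an oriented $3$-manifold that are homotopic as plane fields. Identify the circle bundles $\mathbb{P}\xi_0$ and $\mathbb{P}\xi_1$ using this homotopy. Then their Cartan prolongations are homotopic Engel structures, even if $\xi_0$ is tight and $\xi_1$ is overtwisted.
\end{cor}

For orientable prolongations the analogous statement is known from \cite{pin18,cpp20}. The corollaries are proven in Section \ref{sec:cor}.

\section{The curvature of a family of curves}\label{sec:curves}

Let $B=\R^3\times\Int P$, and write the points of $B\times\R$ as $(b,t)$. A \emph{family of curves} on an open set $\cO\subseteq B\times\R$ is a smooth map $X:\cO\to\R^3\setminus\{0\}$. For each $p$ it defines the plane field $\D=\langle\partial_t,X\rangle$ on an open subset of $\R^3\times\R$. A dot denotes $\partial_t$. We set
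\[
\alpha=\det(X,\dot X,\,\cdot\,),\qquad \kappa=\det(X,\dot X,\ddot X),\qquad \alpha\wedge d_3\alpha=c\cdot\mathrm{vol},
\]
where $\alpha$ is viewed as a $1$-form on $\R^3$ depending on $(p,t)$, and $d_3$ is the differential on $\R^3$. We call $\kappa$ the \emph{curvature}, and we call $X$ \emph{immersed} if $\alpha$ vanishes nowhere. The following criterion is the starting point of \cite{cppp17}.

\begin{lem}\label{lem:criterion}
$\D$ is Engel at a point if and only if $\alpha\neq0$ and $(\kappa,c)\neq(0,0)$ there. At such a point, $\partial_t\in\W$ if and only if $\kappa=0$.
\end{lem}

\begin{proof}
We have $[\D,\D]=\langle\partial_t,X,\dot X\rangle$. This has rank $3$ exactly if $\alpha\neq0$, and then it equals $\ker\alpha$. Moreover, $\alpha\wedge d\alpha=\alpha\wedge d_3\alpha-dt\wedge\alpha\wedge\dot\alpha$. Finally, each of the conditions $\alpha\wedge\dot\alpha=0$ and $[\partial_t,\E]\subseteq\E$ is equivalent to $\ddot X\in\langle X,\dot X\rangle$.
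\end{proof}

A curve \emph{winds about} a vector $a\in\R^3$ if $\alpha(a)>0$ along it. Its image $\bar X$ in the plane $\R^3/\R a$ then rotates monotonically around the origin, and it makes sense to say that it makes more than $n$ turns, for $n\in\Z$. For $a=e_3$ such a curve has the \emph{polar form}
\begin{equation}\label{eq:polar}
X=r\,(\cos\theta,\sin\theta,h(\theta)),\qquad r>0,\quad \dot\theta>0,\qquad \kappa=r^3\dot\theta^3\,(h''+h).
\end{equation}

\begin{lem}\label{lem:moment}
Let $I$ be a compact interval, and let $\bar X:I\to\R^2$ and $\psi:I\to[0,\infty)$ be smooth. Assume that $\bar X(\{\psi>0\})$ is not contained in a closed half-plane through the origin. Then every $q_0\in\R^2$ can be written as $\int g\bar X\,dt$ with $g=\psi e^{\langle q,\bar X\rangle}$ for a unique $q\in\R^2$, which depends smoothly on any parameters.
\end{lem}

\begin{proof}
The function $q\mapsto\int\psi e^{\langle q,\bar X\rangle}dt-\langle q,q_0\rangle$ has positive definite Hessian and tends to $+\infty$ as $|q|\to\infty$. Take its unique critical point.
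\end{proof}

\begin{lem}\label{lem:convexify}
Let $K\subseteq B$ be compact, let $I$ be a compact interval with $K\times I\subseteq\cO$, and let $a$ be a smooth $\R^3$-valued function near $K$. Assume that for each $b\in K$ the arc $X(b,\cdot)|_I$ winds about $a(b)$ and makes more than one turn. Then for any $\eps>0$ there is a function $h$, supported in an arbitrarily small neighbourhood of $K\times I$, such that the families $X_u=X+uha$, $u\in[0,1]$, have the following properties.

(i) $X_u$ is immersed on the support of $h$.

(ii) $\kappa(X_u)\geq\kappa(X)$ everywhere, and $\kappa(X_1)>0$ on $K\times I$.

(iii) $|h|+|\dot h|<\eps$ at all points with $t\notin\Int I$.
\end{lem}

\begin{proof}
We work over a small neighbourhood of $K$. After a unimodular linear change depending on $b$, we have $a=e_3$. Let $\bar X$ consist of the first two components of $X$, and let $m=\bar X\wedge\partial_t\bar X=\alpha(a)>0$. Adding $uha$ does not change $m$, which gives (i).

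The determinant is linear in its last row, so $\kappa(X+ha)=\kappa(X)+\mathcal Lh$. Here $\mathcal L=m\partial_t^2+\dots$ is a linear differential operator in $t$ whose kernel is spanned by the components of $\bar X$. The equation $\mathcal Lh=g$ has the solution
\begin{equation}\label{eq:green}
h(t)=\int_{-\infty}^t g(t')\,\frac{\bar X(t')\wedge\bar X(t)}{m(t')^2}\,dt',
\end{equation}
which vanishes to the right of the support of $g$ provided that $\int g\,m^{-2}\bar X\,dt=0$.

Choose a positive constant $G>\max_{K\times I}(-\kappa)$ and a function $0\leq g_0(t)\leq G$ that equals $G$ on $I$ and is supported in the $\eta$-neighbourhood of $I$. By Lemma \ref{lem:moment} there is a function $g_1(b,t)\geq0$, supported in $t\in\Int I$, such that $g=g_0+g_1$ satisfies the integral condition. Define $h$ by \eqref{eq:green}. For $t\notin\Int I$, it is given by integrating $g_0$ over an interval of length at most $\eta$, either from the left or from the right. Thus (iii) holds for small $\eta$. Finally, multiply $h$ by a cut-off function $\chi(b)\in[0,1]$ that equals $1$ on $K$. Since $\mathcal L(\chi h)=\chi g\geq0$, we obtain (ii).
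\end{proof}

We now describe how loops are inserted. Let $\mu_0(\sigma)=(1,\sigma,\sigma^2/2)$. Fix a curve $\mu:\R\to\R^3$ of positive curvature that agrees with $\mu_0$ for $|\sigma|\geq\frac12$, winds about $e_3$, and makes exactly two more turns than $\mu_0$. To find one, add two turns to the polar form of $\mu_0$ over $[-\frac14,\frac14]$ and apply Lemma \ref{lem:convexify}. Fix also a smooth function $\beta$ with $\beta(\sigma)=0$ for $|\sigma|\leq\frac12$ and $\beta(\sigma)=1$ for $|\sigma|\geq\frac34$.

Let $s(b)$ be a smooth function whose graph lies in $\cO$. For $\delta>0$, let $\Phi_\delta(b)$ be the matrix with columns $X$, $\delta\dot X$, $\delta^2\ddot X$, evaluated at $(b,s(b))$. With $\sigma=(t-s(b))/\delta$, we define
\begin{equation}\label{eq:insert}
X^{s,\delta}=\Phi_\delta\,\mu(\sigma)+\beta(\sigma)\big(X-\Phi_\delta\,\mu_0(\sigma)\big).
\end{equation}
This agrees with $X$ for $|\sigma|\geq\frac34$. The construction commutes with linear maps of $\R^3$ depending on $b$. Note that $\Phi_\delta$ is allowed to be singular.

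\begin{lem}\label{lem:insert}
Let $X$ be immersed, and let $s$ be defined near a compact set $K\subseteq B$. Let $Z$ be a closed subset of $\cO$. For all sufficiently small $\delta$, the following holds over $K$.

(i) $X^{s,\delta}$ is immersed.

(ii) If $X$ is Engel on $Z$, then so is $X^{s,\delta}$. The same is true for each of the conditions $\kappa>0$, $\kappa<0$, and $\alpha(a)>0$, where $a$ is a given continuous function of $b$.

(iii) If $\alpha(a)>0$ along the graph of $s$, then $X^{s,\delta}$ makes exactly two more turns about $a$ than $X$ on $[s-\delta,s+\delta]$.

(iv) If $X$ satisfies the assumption of Lemma \ref{lem:convexify} on a given set $K'\times I$, then so does $X^{s,\delta}$.

The bound on $\delta$ can be chosen uniformly when $s$ varies in a compact smooth family.
\end{lem}

\begin{proof}
Replace $t$ by $t-s(b)$. This changes the coordinate vector fields of $\R^3$ only by multiples of $\partial_t$, so $\D$ is still given by $X$. We may therefore assume $s=0$, and we compute $c$ in these coordinates. A subscript $0$ denotes the value at $t=0$, and a superscript $\delta$ refers to $X^{s,\delta}$.

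For $\frac12\leq|\sigma|\leq1$ we have $X^{s,\delta}-X=(\beta-1)(X-\Phi_\delta\mu_0)$. By Taylor's formula, the $j$-th $t$-derivative of this difference is $O(\delta^{3-j})$ for $j\leq2$, and the same holds after differentiating in $b$. Hence $\alpha$, $\kappa$, and $c$ change by $O(\delta)$ in this zone, which proves (i) and (ii) there.

For $|\sigma|\leq\frac12$ we have $X^{s,\delta}=\Phi_\delta\mu(\sigma)$. Write $\mu=(\mu^1,\mu^2,\mu^3)$ and $m=\mu^1(\mu^2)'-\mu^2(\mu^1)'>0$. Then
\begin{equation}\label{eq:inner}
\kappa^\delta=\kappa_0\det(\mu,\mu',\mu''),\qquad \alpha^\delta=m\,\alpha_0+O(\delta),\qquad c^\delta=m^2c_0+O(\delta).
\end{equation}
The first identity is exact. The second one holds together with its $b$-derivatives, and this implies the third.

The second identity proves (i). Suppose that $X$ is Engel on $Z$. For small $\delta$, all points of $Z$ with $|\sigma|\leq\frac12$ project into a fixed compact subset of $\{t=0\}$ on which $X$ is Engel. Where $\kappa_0\neq0$, we have $\kappa^\delta\neq0$. On the compact subset where $\kappa_0=0$, the function $|c_0|$ has a positive lower bound, so $c^\delta\neq0$ for small $\delta$. By Lemma \ref{lem:criterion}, $X^{s,\delta}$ is Engel on $Z$. The other parts of (ii) follow from \eqref{eq:inner} in the same way.

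In the basis of $\R^3/\R a$ given by $X_0$ and $\delta\dot X_0$, the projection of $X^{s,\delta}$ is $(\mu^1,\mu^2)+O(\delta)$ and that of $X$ is $(1,\sigma)+O(\delta)$. This gives (iii). For (iv), let $I'$ be obtained from $I$ by removing intervals of length $2\delta$ at both ends. For small $\delta$ the arcs of $X$ over $I'$ still make more than one turn. The interval $[s-\delta,s+\delta]$ is either contained in $I$ or disjoint from $\Int I'$, so (iv) follows from (ii) and (iii).
\end{proof}

\section{Loose charts}\label{sec:loose}

A \emph{loose chart} for $X$ is a set
\[
\T=\{(b,t)\mid b\in U,\ t_-(b)\leq t\leq t_+(b)\}\subseteq\cO,
\]
with $U\subseteq B$ open and $t_-<t_+$ smooth, such that $\kappa\neq0$ on $\T$ and each arc $X(b,\cdot)|_{[t_-,t_+]}$ winds about a vector $a(b)$, smooth in $b$, making more than five turns. A change of flow box coordinates changes the arcs only by linear maps, rescalings, and reparametrizations. So the notion makes sense for any nowhere vanishing vector field tangent to $\D$. We denote the region downstream of $\T$ by
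\[
\cO_\T=\{(b,t)\mid b\in U,\ t>t_+(b),\ \{b\}\times[t_-(b),t]\subseteq\cO\}.
\]
It is open, and its fibres over $U$ are non-empty intervals.

Let $\nu(\theta)=(\cos\theta,\sin\theta,1)$. We need the following form of Little's theorem.

\begin{lem}[\cite{lit70}]\label{lem:little}
There is a smooth family of curves $\nu_u:[\pi,6\pi]\to\R^3$, $u\in[0,1]$, of positive curvature, all equal to $\nu$ near the endpoints, such that $\nu_0=\nu$ and $\nu_1=\nu\circ\varphi$. Here $\varphi:[\pi,6\pi]\to[\pi,10\pi]$ is an increasing diffeomorphism.
\end{lem}

\begin{proof}
Little proved that a small circle in $S^2$ traversed twice and the same circle traversed four times are homotopic through closed curves of positive geodesic curvature (see also \cite{sal15}). After rotating these curves, we may assume that they all have the same point and tangent as the circle at a base point. Near this point, their polar forms then satisfy $h=1+O(\theta^2)$. Cutting off $h-1$ by a function of $\log|\theta|$ with small derivatives preserves $h''+h>0$, and makes the curves agree with the circle near the base point. Now cut them open there and extend them by arcs of the circle.
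\end{proof}

\begin{lem}\label{lem:deliver}
Let $X$ be immersed, and let $\T$ be a loose chart over $U$. Let $K\subseteq U$ be compact, and let $s:U\to\R$ be a smooth function with graph in $\cO_\T$. For all small $\delta$ there is a homotopy $X_u$ of immersed families with compact support in $\T\cup\cO_\T$ such that $X_0=X$, and $X_1=X^{s,\delta}$ over a neighbourhood of $K$.

This homotopy preserves the Engel condition on any given closed set. It preserves the other conditions in Lemma \ref{lem:insert} (ii) and (iv) on finitely many given compact sets disjoint from $\T$.
\end{lem}

\begin{proof}
Let $s_0=(t_-+t_+)/2$, and let $K'\subseteq U$ be a compact neighbourhood of $K$. We claim that over $K'$, and for all small $\delta$, there is a homotopy $X'_u$ from $X$ to $X^{s_0,\delta}$ through arcs on $[t_-,t_+]$ with $\kappa\neq0$ that is constant near the endpoints.

After a linear change depending on $b$, possibly including the reflection of the third coordinate, the arcs have the form \eqref{eq:polar} with $\theta(t_-)=0$, $\theta(t_+)>10\pi$, and $\rho=h''+h>0$. We use the following observation twice. Two families of arcs of this form, which agree near the endpoints and have the same total angle, are homotopic through such arcs relative to the endpoints. Indeed, one can interpolate the functions $r(t)$, $\theta(t)$, and $h(\theta)$ linearly.

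Choose a positive function $\rho_1(b,\theta)$ that equals $1$ on $[\pi,6\pi]$ and equals $\rho$ outside $(\frac\pi2,\frac{13\pi}2)$. By Lemma \ref{lem:moment}, after adding a non-negative function supported in $(\frac{13\pi}2,9\pi)$, we have $\int(\rho_1-\rho)(\cos\theta,\sin\theta)\,d\theta=0$. Then there is a solution of $h_1''+h_1=\rho_1$ that agrees with $h$ near both endpoints. By the observation, we may deform $h$ to $h_1$.

On $[\pi,6\pi]$ we have $h_1=1+q_1\cos\theta+q_2\sin\theta$. So this part of the arc is $r\,\Psi\nu(\theta)$, where $\Psi(b)$ is a linear map that fixes $e_3$ and induces the identity on $\R^3/\R e_3$. Deform it through $r\,\Psi\nu_u(\theta)$, using Lemma \ref{lem:little}. The result has positive curvature, winds about $e_3$, and makes two more turns than $X$. By Lemma \ref{lem:insert}, the same is true for $X^{s_0,\delta}$. The observation now proves the claim.

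Choose cut-off functions $\chi_1$ and $\chi_2$ on $U$ such that $\chi_1$ is supported in $\Int K'$, $\chi_2$ is supported in the interior of $\{\chi_1=1\}$, and $\chi_2=1$ near $K$. First perform the homotopy $X'_{u\chi_1(b)}$. It takes place in $\T$ and keeps $\kappa\neq0$ there, so it is Engel on $\T$ by Lemma \ref{lem:criterion}. Then, over $\{\chi_1=1\}$, perform the homotopy $X^{s_u,\delta}$ with $s_u=s_0+u\chi_2(s-s_0)$. The functions $s_u$ do not depend on $\delta$, so Lemma \ref{lem:insert} gives the remaining assertions.
\end{proof}

It remains to find loose charts, and we begin with a model in $J^2(\R,\R)$. In the coordinates $x$, $w$, and $z=(y-xv,v)\in\R^2$, the standard structure \eqref{eq:darboux} is spanned by $\partial_w$ and $\partial_x+w\,e(x)$, where $e(x)=-x\,\partial_{z_1}+\partial_{z_2}$. Given a function $\Gamma(x,\omega,z)$ with $\partial_\omega\Gamma>0$, the equation $w=\Gamma$ defines a new coordinate $\omega$. In the coordinates $(x,\omega,z)$ we have
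\[
\D=\langle\partial_\omega,\ \partial_x+\Gamma e(x)\rangle.
\]
Every vector field $V=V^1\partial_x+V^2\partial_\omega$ on the $(x,\omega)$-plane therefore has a lift
\[
V^\Gamma=V^1\big(\partial_x+\Gamma e(x)\big)+V^2\partial_\omega
\]
tangent to $\D$. The orbits of $V^\Gamma$ are the orbits of $V$ together with the solutions of
\begin{equation}\label{eq:lift}
dz=\Gamma(x,\omega,z)\,e(x)\,dx.
\end{equation}

\begin{lem}\label{lem:model}
There exist a rectangle $Q=(x_-,x_+)\times(-R,R)$, a compactly supported isotopy $\psi_u$ of $Q$ with $\psi_0=\mathrm{id}$, and a function $\Gamma$ on $Q\times\R^2$ with the following properties.

(i) $\partial_\omega\Gamma>0$, and $\Gamma=\omega$ outside a compact subset of $Q$.

(ii) For $V=(\psi_1)_*\partial_x$, the vector field $V^\Gamma$ has loose charts $\T_1,\dots,\T_n$ such that every orbit entering at $x=x_-$ with $|\omega|<R/2$ passes through at least one of them. Each orbit meets these charts in increasing order.
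\end{lem}

\begin{proof}
\emph{Step 1. The function $\Gamma$.} Let $L=12\pi$. Choose a function $G(x,\zeta)$, $\zeta\in\R^2$, with compact support in $\{-1<x<L+1,\ |\zeta|<2L+6\}$, such that
\[
G=-(\zeta_1+x\zeta_2)\qquad\text{near }\{0\leq x\leq L,\ |\zeta|\leq2L+5\}.
\]
Extend it periodically in $\zeta$ under the lattice $(4L+20)\Z^2$. All our choices will be periodic, so we regard $z$ as a point of the quotient torus. Choose points $z^1,\dots,z^n$ such that the open discs of radius $\frac12$ around them cover this torus.

Let $\varrho$ be a function that equals $1$ near $0$ and is supported in $(-\frac12,\frac12)$, and let $H>\sup|\varrho'|\cdot\sup|G|$. Put $\omega_j=jH$ and
\[
\zeta^j=z-z^j-\omega_j\int_0^xe(x')\,dx',\qquad \Gamma=\omega+\sum_{j=1}^n\varrho\Big(\frac{\omega-\omega_j}{H}\Big)\,G(x,\zeta^j).
\]
Then (i) holds for $Q=(-2,L+3)\times(-R,R)$ with $R=2(n+2)H$.

\emph{Step 2. The loose charts.} Consider the lift of $\partial_x$ along the segment $[0,L]\times\{\omega_j+\epsilon\}$, with $|\epsilon|$ small and $|\zeta^j|<1$ at $x=0$. The function $\eta=\zeta^j_1+x\zeta^j_2$ satisfies $\eta'=\zeta^j_2$ and $\eta''=\epsilon+G$. As long as $|\zeta^j|\leq2L+5$, this gives $\eta''=\epsilon-\eta$, so that
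\[
\eta=\epsilon+q_1\cos x+q_2\sin x
\]
with constants $q_1,q_2$. Hence $|\eta|,|\eta'|\leq2$ and $|\zeta^j|\leq2L+4$, and the formula is valid on all of $[0,L]$.

Thus $(q_1,q_2,\epsilon)$ and $x$ are flow box coordinates. The vector field $\partial_\omega$ changes $\epsilon$ at unit speed and preserves $x$, $\eta$, and $\eta'$. In the flow box coordinates it is therefore the curve
\[
X=(-\cos x,-\sin x,1).
\]
This curve has curvature $1$ and makes six turns about $e_3$. So these orbit segments form a loose chart.

\emph{Step 3. The comb.} Consider the following path in $Q$, which is not embedded. It starts at $(0,\omega_1)$, runs horizontally to $(L,\omega_1)$ and back, goes up vertically to $(0,\omega_2)$, runs to $(L,\omega_2)$ and back, and so on up to $\omega_n$. A solution of \eqref{eq:lift} is constant on the vertical segments, and on each return trip it retraces the outward trip. So $z$ has the same value at the beginning of each of the $n$ teeth.

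Make this path embedded and smooth by letting the return trips run at the heights $\omega_j+\epsilon_0$ and by rounding the turns within distance $2\epsilon_0$ of $x=0$ and $x=L$. We keep the outward segments $[0,L]\times\{\omega_j\}$. As $\epsilon_0\to0$, the total variation of $x$ along the turns tends to zero. By continuous dependence of the solutions of \eqref{eq:lift} and compactness of the torus, for small $\epsilon_0$ the value of $z$ at the beginning of any tooth differs by less than $\frac14$ from its value at the beginning of the first.

Extend this path to an embedded arc $\gamma$ in $Q$ that agrees with the axis $\{\omega=0\}$ near $x=x_\pm$. To do so, approach the first tooth from below, and after the last tooth pass to the right at height $(n+1)H$ and descend at $x=L+2$. There is a compactly supported isotopy $\psi_u$ of $Q$ such that $\psi_1$ maps the axis onto $\gamma$. By uniqueness of tubular neighbourhoods, we can arrange that $V=(\psi_1)_*\partial_x$ is a positive multiple of $\partial_x$ near the outward segments.

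Every orbit of $V$ sufficiently close to $\gamma$ runs horizontally through the $n$ teeth, and the estimate for $z$ holds along it with $\frac12$ in place of $\frac14$. We now precompose $\psi_u$ with a compactly supported isotopy ending at a map $(x,\omega)\mapsto(x,k_x(\omega))$. We choose $k_x$ to be independent of $x$ over an interval containing the preimage of the comb, and to compress $[-R/2,R/2]$ into a very short interval around $0$ there. This does not change the orbits of $V$ near the comb, and now all orbits that enter with $|\omega|<R/2$ follow the comb closely.

Let $\T_j$ consist of the passages through the $j$-th outward segment of those lifted orbits that enter with $|\omega|<R/2$ and begin this segment with $|\zeta^j|<1$. It is a loose chart by Step 2. Given a lifted orbit that enters with $|\omega|<R/2$, choose $j$ such that its value of $z$ at the beginning of the first tooth is within $\frac12$ of $z^j$. Then it passes through $\T_j$.
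\end{proof}

We now shrink this model by the dilations \eqref{eq:dilation}. Consider a Darboux chart for a family of Engel structures, together with a vector field $Y$ tangent to $\D$ that satisfies $dx(Y)>0$. Let $K_0\subseteq\Int K_1$ be compact sets in the space of the variables $(y,v,p)$. We call
\[
\Sigma=\{x=0,\ (y,v,p)\in K_1,\ |w|\leq R\}
\]
a \emph{box}, provided that it lies in the chart, and we call $\{x=0,\ (y,v,p)\in K_0,\ |w|\leq R/4\}$ its \emph{core}. The \emph{slab} $S_\lambda$ is obtained from $\Sigma$ by letting $x$ range over $[\lambda x_-,\lambda x_+]$.

The standard structure is invariant under translations in $x$, under the addition of quadratic polynomials in $x$ to $y$ (prolonged to $v$ and $w$), and under the simultaneous scaling of $(y,v,w)$. Hence every point of the chart lies in the interior of the core of an arbitrarily small box contained in a level set of $x$.

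\begin{prop}\label{prop:shrink}
For all small $\lambda>0$ there is a nowhere vanishing vector field $Y^\lambda$ tangent to $\D$, equal to $Y$ outside $S_\lambda$, with the following properties.

(i) Every orbit meeting $S_\lambda$ crosses from $x=\lambda x_-$ to $x=\lambda x_+$, and its points of entry and exit are at distance $O(\lambda)$.

(ii) There are loose charts $\T_1,\dots,\T_n\subseteq S_\lambda$ for $Y^\lambda$, met in increasing order, such that every orbit that enters with $(y,v,p)\in K_0$ and $|w|\leq R/4$ passes through one of them.
\end{prop}

\begin{proof}
It suffices to construct $Y^\lambda$ up to a positive factor, so we may assume that $Y=\partial_x+v\partial_y+w\partial_v+f\partial_w$ for some function $f$. Introduce the dilated coordinates
\[
\hat x=x/\lambda,\qquad \hat z=\big((y-xv)/\lambda^2,\ v/\lambda\big).
\]
In these coordinates $\D$ is again standard, and $\lambda Y=\partial_{\hat x}+w\,e(\hat x)+\lambda f\partial_w$.

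Let $\chi(y,v,p)\in[0,1]$ be a cut-off function in the \emph{undilated} coordinates, equal to $1$ near $K_0$ and supported in $\Int K_1$. Define $\omega$ by
\[
w=\Gamma_\chi:=\omega+\chi\cdot\big(\Gamma(\hat x,\omega,\hat z)-\omega\big).
\]
This is possible because $\partial_\omega\Gamma_\chi>0$. Let $V_u=(\psi_u)_*\partial_{\hat x}$, and let $Q_0\subseteq Q$ be a closed rectangle whose interior contains the supports of all $\psi_u$ and of $\Gamma-\omega$. Let $\chi'(\hat x,\omega,y,v,p)$ be a cut-off function supported in $Q\times\Int K_1$ that equals $1$ near $Q_0\times\operatorname{supp}\chi$. In the coordinates $(\hat x,\omega,\hat z)$, set
\[
Y^\lambda=V^1_\chi\big(\partial_{\hat x}+\Gamma_\chi e(\hat x)\big)+\big(V^2_\chi+\lambda(1-\chi')f\big)\partial_\omega ,
\]
where $V_\chi$ means $V_u$ at $u=\chi(y,v,p)$. This vector field is tangent to $\D$, and it equals $\lambda Y$ near the boundary of $S_\lambda$.

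Along $\D$ we have $dy=v\,dx$ and $dv=w\,dx$, while $dx(Y^\lambda)=\lambda V^1_\chi$. So $y$, $v$, and hence $\chi$ vary at speed $O(\lambda)$. Write $\psi_u^{-1}=(\tau_u,\upsilon_u)$. Since $V_u\tau_u=1$ and $V_u\upsilon_u=0$, we get
\[
Y^\lambda\big(\tau_\chi(\hat x,\omega)\big)=1+O(\lambda),\qquad Y^\lambda\big(\upsilon_\chi(\hat x,\omega)\big)=O(\lambda).
\]
Thus $Y^\lambda$ has no zeros, and its orbits cross the slab in bounded time. At both ends of the slab we have $\upsilon_\chi=w$. This proves (i).

Consider an orbit that enters with $|w|<R/3$ and with $(y,v,p)$ in a small fixed neighbourhood of $K_0$. For small $\lambda$ it stays in the interior of $\{\chi=1\}$. The term containing $f$ changes $\omega$ by $O(\lambda)$ and vanishes over $Q_0$. Hence over $Q_0$ the orbit is one of those in Lemma \ref{lem:model} (ii), and $Y^\lambda=V^\Gamma$ near it. Restricting the loose charts of that lemma to this open set of orbits proves (ii).
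\end{proof}

\begin{prop}\label{prop:cover}
Let $X$ be a family of curves on $\cO$ with $\kappa>0$ outside a compact set $C\subseteq\cO$. Then there is a nowhere vanishing vector field $Y'$ on $B\times\R$, tangent to $\D$ on $\cO$, with the following properties.

(i) $Y'=\partial_t$ outside a compact set $S\subseteq\cO\setminus C$, and every orbit of $Y'$ runs from $t=-\infty$ to $t=+\infty$.

(ii) There are loose charts $\T_1,\dots,\T_r\subseteq S$ for $Y'$, met by every orbit in increasing order, such that every point of $C$ is joined to one of them by a backward orbit segment of $Y'$ contained in $\cO$.
\end{prop}

\begin{proof}
Followed backwards, the vertical line through a point of $C$ reaches $\cO\setminus C$ before it leaves $\cO$. We can therefore find finitely many compact sets $K_i\times[t_i,t_i']\subseteq\cO$ whose interiors cover $C$, such that each $K_i\times\{t_i\}$ lies in a Darboux chart contained in $\cO\setminus C$. After a small perturbation and a reordering, we have $t_1<t_2<\cdots$. Choose compact neighbourhoods $K_i^+$ of $K_i$ and a number $\vartheta>0$ such that the intervals $[t_i-\vartheta,t_i+\vartheta]$ are disjoint and each \emph{window} $K_i^+\times[t_i-\vartheta,t_i+\vartheta]$ lies in the corresponding chart. By Lemma \ref{lem:criterion} we have $\partial_t\notin\W$ there. So we may assume $dx(\partial_t)>0$, replacing $(x,v)$ by $(-x,-v)$ if necessary.

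In the interior of the $i$-th window, choose finitely many boxes, each in a level set of $x$, such that every vertical line over $K_i$ meets the interior of one of their cores. This is an open condition, so we may assume that the levels are distinct. Order all boxes first by $i$ and then by their level. For small $\lambda$ their slabs are disjoint. Let $S$ be the union of the slabs, and let $Y'$ be obtained by applying Proposition \ref{prop:shrink} to $\partial_t$ in each of them.

Outside the slabs $t$ is increasing along $Y'$, and so is $x$ within each window. Together with Proposition \ref{prop:shrink} (i), this shows that an orbit crosses each slab at most once, does so in the chosen order, and stays $O(\lambda)$-close to a vertical line while it is outside the slabs. This proves (i), and it orders the loose charts as required.

A point of $C\cap(K_i\times[t_i,t_i'])$ lies above the $i$-th window. For small $\lambda$, its backward orbit stays in $\cO$ until it has crossed this window. By compactness, this orbit enters one of the slabs there at a point as in Proposition \ref{prop:shrink} (ii). This proves (ii).
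\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first solve the extension problem in a flow box.

\begin{prop}\label{prop:local}
Consider a family of formal Engel structures on an open set $\cO\subseteq B\times\R$ that is genuine outside a compact subset. Assume that $\partial_t\in\D\setminus\W$ everywhere. Then the family is homotopic, with compact support in $\cO$, to a family of Engel structures.
\end{prop}

\begin{proof}
\emph{Step 1. Reduction to immersed curves.} Locally write $\D=\langle\partial_t,X\rangle$ with $X\in S^2$. The isomorphisms \eqref{eq:isos} send $\partial_t\wedge X$ to a vector $X_1$ modulo $\D$, and $\partial_t\wedge X_1$ to a vector $X_2$ modulo $\E$. Reversing $X$ reverses all three vectors. So there is a unique global choice of $X$ with $\det(X,X_1,X_2)>0$.

Hence a formal Engel structure with $\partial_t\in\D\setminus\W$ consists of a map $X:\cO\to S^2$, a non-zero vector $X_1\in T_XS^2$, and some \emph{auxiliary data}. These are the line $\W\subseteq\D$ transverse to $\partial_t$ and a positive scale factor, and they form a section of a bundle with contractible fibres. Where the structure is genuine, we have $X_1=\dot X$ and $\kappa>0$.

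The relation $\dot X\neq0$ for maps to $S^2$ is open and ample. By the relative h-principle for open ample relations (\cite{gro86}, \cite[Theorem 18.4.1]{em02}), after a compactly supported homotopy we have $X_1=\dot X$ everywhere. Now $X$ is immersed, and outside a compact set $C\subseteq\cO$ the structure is genuine with $\kappa>0$.

\emph{Step 2. Change of vector field.} Apply Proposition \ref{prop:cover}. The flow of $Y'$ gives a diffeomorphism of $B\times\R$ over $P$ that takes $Y'$ to $\partial_t$ and is the identity for $t\ll0$. From now on we use these coordinates. We again write $\D=\langle\partial_t,X\rangle$, keeping the orientation of $\D$. Then $X$ is immersed, and it is Engel outside $C$. Outside $S$, the curves have changed only by linear maps of positive determinant and by shifts of $t$.

We have loose charts $\T_1,\dots,\T_r$ with $C\subseteq\bigcup_i\cO_{\T_i}$. Choose compact sets $N$ and $N'$ with
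\[
C\subseteq\Int N,\qquad N\subseteq\Int N',\qquad N'\subseteq\bigcup_i\cO_{\T_i}\setminus S,
\]
and write $N=C_1\cup\dots\cup C_r$ with compact sets $C_i\subseteq\cO_{\T_i}$. Call a family of curves on $\cO$ \emph{admissible} if it is immersed, is Engel on $\cO\setminus\Int N$, and satisfies $\kappa>0$ on $N'\setminus\Int N$. The family $X$ is admissible.

\emph{Step 3. Making the curvature positive on $N$.} We show by descending induction on $i$ that $X$ is homotopic, with compact support and through admissible families, to a family that has $\kappa>0$ on $C_i\cup\dots\cup C_r$ and is unchanged on $\T_1,\dots,\T_{i-1}$.

Assume that this has been achieved for $i+1$, which is vacuous for $i=r$. Denote the current family again by $X$, so that $\T_i$ is still a loose chart. Divide the $t$-axis into intervals $I_l=[\tau_l,\tau_{l+1}]$ of equal length, and let $K_l$ be the projection of $C_i\cap(B\times I_l)$ to $B$. Only finitely many $K_l$ are non-empty. If the intervals are short enough, then
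\[
K_l\times I_l\subseteq\cO_{\T_i}\cap\Int N',
\]
and $X$ winds about the vector $a_l(b)=(X\times\dot X)(b,\tau_l)$ on $K_l\times I_l$.

For each $l$ in turn, choose a function $s$ with graph in $\cO_{\T_i}$ that equals the midpoint of $I_l$ near $K_l$. Apply Lemma \ref{lem:deliver} with $K=\bigcup_{l'}K_{l'}$. We take $\delta$ so small that the following properties are preserved: admissibility, the inequality $\kappa>0$ on $C_{i+1}\cup\dots\cup C_r$, the winding about $a_{l'}$ on every $K_{l'}\times I_{l'}$, and the number of turns being more than one wherever we have already arranged this. Over a neighbourhood of $K$, the new family agrees with the old one on $\T_i$. After restricting $\T_i$ to this neighbourhood, we can therefore go on to the next $l$. By Lemma \ref{lem:insert} (iii), in the end every $K_l\times I_l$ satisfies the assumption of Lemma \ref{lem:convexify}.

Now apply Lemma \ref{lem:convexify} to these sets one after the other, with support in $\Int N'$. By part (iii) of that lemma, the curves and their first $t$-derivatives change arbitrarily little over the other intervals, so the assumption continues to hold for the sets not yet treated. The curvature never decreases. Hence the families stay admissible, and in the end $\kappa>0$ on $C_i\cup\dots\cup C_r$.

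All these homotopies are supported in $\T_i\cup\cO_{\T_i}\cup N'$. Because of the ordering of the loose charts, this set is disjoint from $\T_1,\dots,\T_{i-1}$. This completes the induction.

\emph{Step 4. The formal homotopy.} We have constructed a compactly supported homotopy $X_u$ of admissible families whose endpoint has $\kappa>0$ on $N$. This endpoint is Engel on all of $\cO$. On $\cO\setminus\Int N$, each $X_u$ induces a genuine structure. On $N'$, the pair $(X_u,\dot X_u)$ determines a formal Engel structure up to auxiliary data, as in Step 1. On the overlap $N'\setminus\Int N$ we have $\kappa>0$, so the genuine structure is of this form. The auxiliary data are thus prescribed on the overlap, at $u=0$ by the given formal structure, and at $u=1$ by the final Engel structure. They extend over $N'\times[0,1]$ because the fibres are contractible. This gives the required homotopy.
\end{proof}

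\begin{proof}[Proof of Theorem \ref{thm:main}]
The Engel condition defines an open subset $\mathcal R$ of the space of $2$-jets of plane fields. The $1$-jet of $\D$ determines the bracket $\det\D\to TM/\D$. Once the $1$-jet is fixed, the $2$-jet determines the bracket $\D\otimes\E/\D\to TM/\E$. Both assignments are surjective affine maps, and the two brackets are non-zero exactly on $\mathcal R$. They are equivalent to the data $(\E,\W)$ and \eqref{eq:isos}. So $\mathcal R$ fibres over the bundle of formal Engel structures with contractible fibres. We may therefore lift the given family to a family of sections of $\mathcal R$ that is holonomic near $A\times P$ and for $p$ near $\partial P$.

Choose a locally finite triangulation of $M$ that is fine enough for the following two conditions to hold. First, there is a subcomplex $A'$ containing $A$ in its interior such that the family is holonomic near $A'\times P$. Second, each $4$-simplex $\Delta$ lies in a coordinate chart in which, for every $p$, the planes $\D_p$ and the lines $\W_p$ vary by an angle of less than $\frac1{100}$ over a neighbourhood of $\Delta$.

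Let $M^{(3)}$ be the $3$-skeleton. We apply the holonomic approximation theorem in its parametric and relative form \cite[Theorem 3.1.2]{em02}. It gives $C^0$-small diffeomorphisms $g_p$ of $M$ and an arbitrarily $C^0$-small deformation of our sections, after which they are holonomic near $g_p(M^{(3)})$. Near $A'$, and for $p$ near $\partial P$, we have $g_p=\mathrm{id}$ and the sections are unchanged. Since $\mathcal R$ is open, the deformation takes place in $\mathcal R$. We pass back to the associated formal Engel structures.

For each $4$-simplex $\Delta$ not in $A'$, consider the open set
\[
\cO_\Delta=\{(q,p)\mid p\in\Int P,\ q\in g_p(\Int\Delta)\}.
\]
These sets are pairwise disjoint. The family is genuine outside their union, and on each of them it is genuine outside a compact subset.

Since $P$ is contractible, we can choose unit vectors $Y^0_p\in\D_p$ orthogonal to $\W_p$ at the barycentre of $\Delta$, depending smoothly on $p$. Let $t_p=\langle Y_p^0,\cdot\rangle$ be the corresponding linear function on the chart, and let $Y_p$ be the orthogonal projection of the constant vector field $Y^0_p$ to $\D_p$. By the choice of the triangulation, we have $Y_p\notin\W_p$ and $dt_p(Y_p)>0$ on $\cO_\Delta$. Normalize $Y_p$ so that $dt_p(Y_p)=1$. After shrinking $\cO_\Delta$ slightly, we can extend $Y_p$ to a vector field on $\R^4$ that satisfies the same equation and equals $Y_p^0$ outside a compact set. Its flow identifies $\cO_\Delta$ with an open subset of $B\times\R$ in such a way that $Y_p=\partial_t$.

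Proposition \ref{prop:local} now makes the family genuine on $\cO_\Delta$ by a compactly supported homotopy. Performing these homotopies for all $\Delta$ at the same time proves the theorem.
\end{proof}

\section{Proofs of the Corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:equivalence}]
Consider a family of formal Engel structures parametrized by a disc $P$ that is genuine over $\partial P$. After reparametrizing and smoothing, we may assume that it is smooth and genuine for all $p$ near $\partial P$. Theorem \ref{thm:main} with $A=\emptyset$ deforms it, relative to $\partial P$, to a family of Engel structures. For all $k\geq0$ together, this says that the inclusion is a weak homotopy equivalence.

Orientations of $\W$ and $\D$ can be carried along any homotopy. By \eqref{eq:isos} they induce orientations of $\E/\D$ and $TM/\E$. Conversely, a complete flag with all four successive quotients oriented determines the isomorphisms \eqref{eq:isos} up to positive factors. The space of such flags is homotopy equivalent to the space of trivializations of $TM$.
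\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:extension}]
Let $M$ be the interior of the manifold, and let $A\subseteq M$ be the part of a thin closed collar of the boundary that lies in $M$. Apply Theorem \ref{thm:main} with $k=0$ for the first statement and with $k=1$ for the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cartan}]
Let $\xi$ be any plane field on the $3$-manifold $N$, and let $\pi:\mathbb P\xi\to N$ be the bundle of lines in $\xi$. At a line $\ell$, set $\W=\ker d\pi$, $\D=d\pi^{-1}(\ell)$, and $\E=d\pi^{-1}(\xi)$. Then $[\D,\D]=\E$, which gives the first isomorphism in \eqref{eq:isos}. The orientation of $N$ determines an isomorphism $\det\xi\cong TN/\xi$ up to a positive factor, and this gives the second. With the appropriate sign convention, the resulting formal Engel structure is the Cartan prolongation whenever $\xi$ is a positive contact structure. A homotopy of plane fields from $\xi_0$ to $\xi_1$ therefore yields a formal homotopy between their prolongations, and Corollary \ref{cor:equivalence} applies.
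\end{proof}

\end{document}
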